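\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\se}{\mathrm{se}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sel}{\widehat{\mathcal S}}

\title{\bf False Discovery Rate Control in Fixed-Design Logistic Regression up to the Sharp Threshold $p\asymp n/\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
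Fixed-design methods for controlling the false discovery rate (FDR) in regression rely on the geometry of the linear model. For logistic regression, the available guarantees need a model for the covariates, a sparse coefficient vector, or a number of predictors $p$ far below the sample size $n$. We show that none of these is needed up to $p\asymp n/\log n$, and that this threshold is sharp. We propose the complex bootstrap, which averages roots of the likelihood equations reweighted by random complex numbers whose moments beyond the first all vanish. This cancels the bias of maximum likelihood to all orders at once. For bounded log-odds and every deterministic design whose largest leverage is $o(1/\log n)$, the estimator is computable in polynomial time and asymptotically normal at the Cram\'er--Rao variance. A step-up rule built on it controls the FDR in finite samples under arbitrary correlation among the predictors. It discovers almost all of any $k=o(p)$ coefficients that exceed $\sqrt{2\log(p/k)}$ standard errors by a fixed factor. Conversely, there are designs with leverage of order $p/n$ at which coefficients of size $e^{-O(n/p)}$ can be neither estimated nor reliably discovered with FDR control. Once $p$ exceeds a constant multiple of $n/\log n$, such coefficients are polynomially larger than their standard errors.
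\end{abstract}

\section{Introduction}

Many variable selection problems have a binary response and covariates whose distribution the analyst is unwilling to model. The usual error criterion is the false discovery rate (FDR) of \citet{BH1995}. In the Gaussian linear model with $n>p$, it can be controlled conditionally on the design by the knockoff filter \citep{BC2015}, by conditional calibration \citep{FL2022}, and asymptotically by mirror statistics \citep{Xing2023,Dai2023a,PY2026}. These methods remove the nuisance coefficients by linear projection. In logistic regression no projection removes them, and \citet{PY2026} close by raising the extension to this model as an open problem.

The difficulty is already present for one coefficient. Classical normal approximations for the maximum likelihood estimator need $p^2/n$ to be small \citep{Portnoy1988,HeShao2000}. Beyond that range its bias can exceed its standard error, as in the incidental parameter problem of \citet{NS1948}, and the usual $p$-values can fail \citep{Fan2019}. First-order corrections such as that of \citet{Firth1993} remove the leading term of the bias, and \citet{Lin2024} prove that the jackknife extends normality to $p$ of order $n^{2/3}$. Exact conditional tests \citep{Cox1958,MP1995} are valid in every dimension, but they are degenerate whenever the sufficient statistic for the nuisance coefficients determines the test statistic. \citet{BJ2022} relax the conditioning at the price of an approximation error.

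Larger dimensions have been reached under further structure. Model-X knockoffs \citep{Candes2018} use the distribution of the covariates. The corrections of \citet{SC2019} and \citet{Zhao2022} allow $p$ proportional to $n$ for Gaussian covariates. The mirror methods of \citet{Dai2023b} for generalised linear models use either that theory or sparsity. For smooth functionals of identically distributed observations, iterated bias reduction gives efficiency for $p\le n^{\alpha}$, $\alpha<1$ \citep{Kolt2022}, and \citet{CK2026} reach $p\log^2n=o(n)$ for linear regression and precision matrices. For models with many fixed effects, \citet{DW2023} and \citet{BJW2024} construct corrections of arbitrary order. To our knowledge, the largest dimension at which logistic regression permits efficient inference for general fixed designs has not been determined.

We determine it, with an estimator that we call the complex bootstrap. Each observation receives an independent complex weight $w$ with $\E w=1$ and $\E w^k=0$ for all $k\ge2$. We solve the weighted likelihood equations over $\C^p$ and average the real parts of the solutions over draws of the weights. Random weighting of the likelihood is due to \citet{NR1994}. The use of imaginary noise to cancel bias goes back to \citet{Stefanski1989} and \citet{NS2002}, who treat Gaussian measurement error of known variance. Our weights need no knowledge of the noise distribution, and they act as a jackknife \citep{Quenouille1956} of infinite order.

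There are three main results, all for bounded log-odds. First, the estimator equals the efficient score term plus a negligible sub-Gaussian remainder whenever the largest leverage is $o(1/\log n)$. For balanced designs this means $p=o(n/\log n)$. Second, it yields finite-sample FDR control with no sparsity, signal-strength or weak-dependence condition, and with the first-order detection boundary of exact Gaussian $z$-statistics. Third, the leverage condition cannot be weakened by more than a constant factor, for any method.

\section{Complex Bootstrap}

\subsection{Problem Setup}

The design $X\in\R^{n\times p}$ is deterministic, of full column rank, with rows $x_i^\top$ and $n\ge3$. The responses are independent, with
\[
y_i\sim\mathrm{Bernoulli}\{\mu(\theta_i)\},\qquad \theta_i=x_i^\top\beta,\qquad \mu(z)=\frac1{1+e^{-z}}.
\]
Write $\epsilon_i=y_i-\mu(\theta_i)$ and $v_i=\mu'(\theta_i)$. The Fisher information and the Cram\'er--Rao standard error for $u^\top\beta$ are
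\[
H=\sum_{i=1}^nv_ix_ix_i^\top,\qquad \se(u)=(u^\top H^{-1}u)^{1/2},
\]
and $\se_j$ is the standard error for $\beta_j$. The null set is $\mathcal H_0=\{j:\beta_j=0\}$, with $p_0=|\mathcal H_0|$. A selected set $\Sel$ has $\mathrm{FDR}=\E\{|\Sel\cap\mathcal H_0|/(|\Sel|\vee1)\}$. Probabilities are over the responses and any randomisation of the procedure. We write $\|\cdot\|$ for the Euclidean and operator norms, and $b^*$ for the conjugate transpose.

Our conditions involve the design through its largest leverage,
\[
h=\max_ix_i^\top(X^\top X)^{-1}x_i\ \ge\ \frac pn,\qquad\qquad \rho=(h\log n)^{1/2}.
\]

\begin{assumption}[Bounded log-odds]\label{as:B}
$\max_i|\theta_i|\le B$ for a known $B\ge1$.
\end{assumption}

\begin{assumption}[Leverage]\label{as:h}
$\rho\le\Lambda^{-4}$, where $\Lambda=e^{C_0B}$ and $C_0$ is a sufficiently large universal constant.
\end{assumption}

For fixed $B$, Assumption~\ref{as:h} says that $h\log n$ is below a constant. Leverage depends only on the column space of $X$, so the assumption places no restriction on the correlations among the predictors. The bound $B$ may grow: if $B=o(\log n)$ and $h\le n^{-c}$ for some $c>0$, the assumption holds for large $n$. The procedure does not use $C_0$. Throughout, $\kappa=\mu'(B+1)$, which lies in $[e^{-4B},1/4]$.

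\subsection{Complex Weights}

Let $R=200/\kappa$ and $a=8/R^2$. A weight $w$ equals $1$ with probability $1-a$. Otherwise $w=Re^{\mathrm i\phi}$, where $\phi\in[0,2\pi)$ has density
\begin{equation}\label{eq:law}
\frac1{2\pi}\bigg\{1+\frac2R\cos\phi-\frac{2(1-a)}a\sum_{k\ge2}R^{-k}\cos k\phi\bigg\}.
\end{equation}

\begin{lemma}[Moments of the weights]\label{lem:weights}
The function \eqref{eq:law} is a probability density, and $\E|w-1|\le\kappa/20$. For every $f$ that is continuous on $\{|z|\le R\}$ and holomorphic in its interior,
\begin{equation}\label{eq:key}
\E f(w)=f(0)+f'(0).
\end{equation}
\end{lemma}

Both properties are needed. Identity \eqref{eq:key} removes the bias. The bound on $\E|w-1|$ keeps the weighted equations close enough to the likelihood equations to have at most one root in the region of interest.

\subsection{The Estimator}

For independent weights $w=(w_1,\dots,w_n)$, define
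\[
S_w(b)=\sum_{i=1}^nw_ix_i\{\mu(x_i^\top b)-y_i\},\qquad W(w)=\sum_{i=1}^n|w_i-1|\,x_ix_i^\top,
\]
where $b$ ranges over the convex set
\[
D=\big\{b\in\C^p:\ |\re x_i^\top b|\le B+1,\ |\im x_i^\top b|\le1\ \text{ for all }i\big\}.
\]

\begin{lemma}[Uniqueness]\label{lem:unique}
If $W(w)\preceq(\kappa/5)X^\top X$, there is exactly one $\tilde\beta(w)\in D$ such that
\[
\re\big\{(b-\tilde\beta(w))^*S_w(\tilde\beta(w))\big\}\ge0\quad\text{for all }b\in D.
\]
Any root of $S_w$ in $D$ equals $\tilde\beta(w)$. In coordinates with $X^\top X=I_p$, it is the fixed point of $b\mapsto\Pi_D\{b-(\kappa/3)S_w(b)\}$, where $\Pi_D$ is the projection onto $D$. This map is a contraction with factor $(1-\kappa^2/9)^{1/2}$.
\end{lemma}

Set $\tilde\beta(w)=0$ when the condition on $W(w)$ fails. With $T=\lceil1/h\rceil$ independent weight vectors, the complex bootstrap estimator is
\begin{equation}\label{eq:est}
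\hat\beta=\frac1T\sum_{t=1}^T\re\tilde\beta(w^{(t)}).
\end{equation}
The estimated standard errors $\widehat\se(u)$ and $\widehat\se_j$ use $\widehat H=\sum_i\mu'(x_i^\top\hat\beta)x_ix_i^\top$ in place of $H$.

The mechanism is as follows. The response $y_i$ enters $S_w$ only through the product $w_iy_i$. If the root is holomorphic in $w_i$, then by \eqref{eq:key} its average over $w_i$ is an affine function of $y_i$. Replacing $y_i$ by its mean therefore leaves the expected root unchanged. After all $n$ responses have been replaced, the root is exactly $\beta$.

To make this rigorous we must keep the fitted log-odds away from the poles of $\mu$. This requires a bound on the bias of every fitted value, which is itself the quantity being estimated. The proof obtains the two bounds together, by induction on the number of responses that are random.

\subsection{Efficiency}

\begin{theorem}[Efficient expansion]\label{th:exp}
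Under Assumptions~\ref{as:B} and~\ref{as:h}, for every $u\in\R^p$ and $t\ge1$,
\begin{equation}\label{eq:exp}
\Prob\Big\{\big|u^\top(\hat\beta-\beta)-u^\top H^{-1}X^\top\epsilon\big|>\Lambda\rho\,t\,\se(u)\Big\}\le4e^{-t^2}+n^{-5},
\end{equation}
and
\begin{equation}\label{eq:sup}
\Prob\Big\{\max_i|x_i^\top(\hat\beta-\beta)|>\Lambda\rho\Big\}\le n^{-5}.
\end{equation}
\end{theorem}

The leading term $u^\top H^{-1}X^\top\epsilon$ is a sum of independent centred variables with variance $\se(u)^2$. The remainder is smaller by the factor $\Lambda\rho$.

\begin{corollary}[Asymptotic normality]\label{cor:clt}
Under Assumptions~\ref{as:B} and~\ref{as:h}, for every $u\ne0$,
\[
\sup_{x\in\R}\bigg|\Prob\bigg\{\frac{u^\top(\hat\beta-\beta)}{\widehat\se(u)}\le x\bigg\}-\Phi(x)\bigg|\le(h\log n)^{1/4}.
\]
\end{corollary}

For fixed $B$ and $h\log n\to0$, Wald intervals centred at $\hat\beta$ thus have asymptotically exact coverage and the Cram\'er--Rao length. This holds uniformly over designs, coefficient vectors and contrasts.

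\subsection{Finite-sample FDR Control}

Let $Z_j=\hat\beta_j/\widehat\se_j$ and $\eta=\rho^{1/2}$, and define
\begin{equation}\label{eq:p}
P_j=\min\big\{1,\ 3e^{-(1-\eta)Z_j^2/2}+n^{-4}\big\}.
\end{equation}
The Benjamini--Hochberg thresholds can exceed their nominal level even for exactly Gaussian correlated statistics \citep{Dobriban2026,Lei2026}. We therefore use reshaped thresholds, in the manner of \citet{BY2001} and \citet{BR2008}. For a level $q\in(0,1)$, let
\begin{equation}\label{eq:stepup}
\alpha_r=\frac{q\,r}{6p\log^2(2ep/r)},\qquad \hat k=\max\{r:P_{(r)}\le\alpha_r\},\qquad \Sel=\{j:P_j\le\alpha_{\hat k}\},
\end{equation}
where $P_{(1)}\le\dots\le P_{(p)}$, and $\Sel=\emptyset$ if no such $r$ exists. Algorithm~\ref{alg} collects the steps.

\begin{algorithm}[htbp]
\caption{Variable selection by the complex bootstrap}\label{alg}
\begin{algorithmic}[1]
\Require $(y,X)$, $B$, $q$
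\For{$t=1,\dots,\lceil1/h\rceil$}
\State Draw independent weights $w_1^{(t)},\dots,w_n^{(t)}$ as in \eqref{eq:law}
\State Compute $\tilde\beta(w^{(t)})$ by the iteration of Lemma~\ref{lem:unique}
\EndFor
\State Form $\hat\beta$ by \eqref{eq:est} and $P_1,\dots,P_p$ by \eqref{eq:p}
\Ensure $\Sel$ from \eqref{eq:stepup}
\end{algorithmic}
\end{algorithm}

\begin{theorem}[FDR control]\label{th:fdr}
Under Assumptions~\ref{as:B} and~\ref{as:h}, $\Prob(P_j\le\alpha)\le\alpha$ for all $j\in\mathcal H_0$ and $\alpha\in[0,1]$. The set $\Sel$ satisfies
\[
\mathrm{FDR}\le q\,p_0/p.
\]
\end{theorem}

The bound has no error term, and the number of non-zero coefficients is unrestricted.

\subsection{Power Analysis}

\begin{theorem}[Power]\label{th:power}
Fix $q\in(0,1)$ and $c>0$. Consider a sequence of problems satisfying Assumptions~\ref{as:B} and~\ref{as:h}, with $\rho\to0$. Let $\mathcal K$ be a set of $k$ predictors such that $p/k\to\infty$ and
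\[
|\beta_j|\ge(1+c)\,\se_j\sqrt{2\log(p/k)}\quad\text{for all }j\in\mathcal K.
\]
Then $\E|\Sel\cap\mathcal K|/k\to1$.
\end{theorem}

No further condition is placed on the coefficients outside $\mathcal K$, and the procedure is not told $k$. The boundary $\sqrt{2\log(p/k)}$ is that of the Benjamini--Hochberg procedure for independent Gaussian statistics, where it is optimal \citep{AC2017}. To first order, nothing is lost to the non-linear link or to the reshaping.

\subsection{The Dimension Threshold}

The leverage condition is a property of the problem and not of the method. Let $\mathcal B=\{\beta:\max_i|x_i^\top\beta|\le1\}$.

\begin{theorem}[Impossibility]\label{th:lower}
Let $2\le m\le G$ be powers of two, and put $n=Gm$, $p=G+G/m$ and $\delta=e^{-12m}$. There are a design with entries in $\{-1,0,1,2\}$ and $h\le5p/n$, and a set $\mathcal J$ of $G/m$ of its columns, with the following properties.
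\begin{enumerate}
\item[(a)] $\se_j\le5/\sqrt p$ for all $j\in\mathcal J$ and $\beta\in\mathcal B$.
\item[(b)] For every $j\in\mathcal J$, every estimator $\check\beta_j$ satisfies $\sup_{\beta\in\mathcal B}\Prob(|\check\beta_j-\beta_j|\ge\delta/2)\ge1/2$.
\item[(c)] Let $\Sel$ be any procedure with $\mathrm{FDR}\le q$ for all $\beta\in\mathcal B$, and let $1\le k\le G/m$. There are $\mathcal K\subseteq\mathcal J$ of size $k$ and $\beta\in\mathcal B$, with $\beta_j=\delta/k$ on $\mathcal K$, such that
\[
\E|\Sel\cap\mathcal K|/k\le q+e^{-m}.
\]
\end{enumerate}
\end{theorem}

Here $m$ lies between $n/p$ and $3n/(2p)$. If $m\le(\log n)/48$, then $\delta\ge n^{-1/4}$, which is at least $n^{1/4}/\sqrt{\log n}$ standard errors. If $m=o(\log n)$, then $\delta=n^{-o(1)}$.

Theorems~\ref{th:exp}--\ref{th:lower} therefore locate the threshold. Fix $B$ and consider all designs with $h\le5p/n$. Estimation at the Cram\'er--Rao rate, with finite-sample FDR control, is possible at every one of them when $p\le c_Bn/\log n$ for a constant $c_B>0$. It is efficient when $p=o(n/\log n)$. When $p$ is a large enough constant multiple of $n/\log n$, there are such designs at which every method loses a power of $n$.

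\begin{remark}
The proof of Theorem~\ref{th:lower} gives two priors on the nuisance coefficients under which the data have exactly the same distribution. Matching priors is a standard device for functional estimation \citep{CL2011}, and the construction is related to the failure of identification in short binary panels \citep{Chamberlain2010}. The theorem concerns the worst design. It does not conflict with the results of \citet{SC2019} for Gaussian covariates.
\end{remark}

\subsection{Computational Cost}

Each of the $T\le n/p+1$ fits needs $O\{\kappa^{-2}\log(nB)\}$ iterations to reach an error $e$ with $\|Xe\|\le1/n$. An error of that size is absorbed by the constants in Theorem~\ref{th:exp}. Each iteration evaluates $S_w$ and projects onto a polytope with $4n$ constraints. The cost is thus polynomial in $n$ and $e^B$, and hence in $n$ under Assumption~\ref{as:h}.

\section{Conclusion}

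For logistic regression with bounded log-odds, efficient inference and finite-sample FDR control are possible at every fixed design whose largest leverage is $o(1/\log n)$, and the order $1/\log n$ cannot be improved. Neither a model for the covariates nor sparsity is needed. The bias is removed by one identity, \eqref{eq:key}, without computing any term of its expansion.

The results have limits. The bound $B$ must be supplied, and validity is not claimed when it is violated. The constants are large and have not been optimised, and we report no numerical experiments, so the contribution is theoretical. The thresholds \eqref{eq:stepup} are optimal only to first order.

Two questions remain. One is whether the worst-case estimation error beyond the threshold is $e^{-\Theta(n/p)}$, as Theorem~\ref{th:lower} suggests. The other is how far the construction extends. The cancellation uses only independence, a correctly specified mean and a holomorphic link, which makes other generalised linear models natural candidates.

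\newpage
\begin{center}
{\large\bf SUPPLEMENTARY MATERIAL}
\end{center}

The estimator is equivariant under invertible linear changes of coordinates. Except in the proof of Theorem~\ref{th:lower}, we therefore assume $X^\top X=I_p$. Then $\|x_i\|^2\le h$, $\sum_i|x_i^\top u|^2=\|u\|^2$ for $u\in\C^p$, and $\kappa I_p\preceq H\preceq I_p/4$. We regard $\C^p$ as a real inner product space with $\langle u,d\rangle=\re u^*d$.

The symbols $C$ and $A$ denote positive quantities bounded by $e^{cB}$ for a universal $c$, and $C$ may change from line to line. Exponents $K$ are universal constants. By taking $C_0$ large we may assume $C\le\Lambda$ and $C\rho\le1$ for each of the finitely many such quantities that occur. Since $n^{-1/2}\le\sqrt h\le\rho$, this also makes $n$ large and $Ch$ small.

We use one inequality repeatedly. If $|e_i|\le L_i|x_i^\top d|$ for all $i$, then the Cauchy--Schwarz inequality gives
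\begin{equation}\label{eq:cs}
\Big\|\sum_ix_ie_i\Big\|\le\Big\|\sum_iL_ix_ix_i^\top\Big\|\,\|d\|.
\end{equation}

\subsection*{Auxiliary Lemmas}

\begin{lemma}\label{lem:mu}
If $|\im z|\le1$, then $|\mu'(z)|\le1/3$, $|\mu''(z)|\le|\mu'(z)|$ and $\re\mu'(z)\ge\mu'(\re z)/2$.
\end{lemma}

\begin{proof}
We have $\mu'(z)=\{4\cosh^2(z/2)\}^{-1}$ and $\mu''(z)=-\mu'(z)\tanh(z/2)$. For $z=x+\mathrm is$ with $|s|\le1$,
\[
|\cosh(z/2)|^2=\sinh^2(x/2)+\cos^2(s/2),\qquad|\sinh(z/2)|^2=\sinh^2(x/2)+\sin^2(s/2).
\]
Hence $3/4\le|\cosh(z/2)|^2\le\cosh^2(x/2)$ and $|\tanh(z/2)|\le1$. Finally $|\arg\cosh(z/2)|\le|s|/2$, so $\re\mu'(z)\ge\cos(1)\,\mu'(x)$.
\end{proof}

\begin{lemma}[Weighted Gram matrices]\label{lem:gram}
For every fixed $K$, with probability at least $1-n^{-K}$,
\[
\|W(w)\|\le\kappa/10\qquad\text{and}\qquad\Big\|\sum_i(w_i-1)v_ix_ix_i^\top\Big\|\le C\rho.
\]
\end{lemma}

\begin{proof}
The matrix Bernstein inequality \citep[Theorem~1.4]{Tropp2012} states that independent centred symmetric $p\times p$ matrices $Y_i$, with $\|Y_i\|\le b$ and $\|\sum_i\E Y_i^2\|\le s^2$, satisfy $\Prob(\|\sum_iY_i\|\ge t)\le2p\exp\{-t^2/(2s^2+2bt/3)\}$. Apply it to $W-\E W$, and to the real and imaginary parts of the second sum, which is centred because $\E w_i=1$. In each case $b=(R+1)h$ and $s^2=(R+1)^2h$ are admissible. As $p\le n$, all three norms are at most $C\rho$ with the stated probability. Lemma~\ref{lem:weights} gives $\|\E W\|\le\kappa/20$.
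\end{proof}

The next lemma is the entropy method \citep[Chapter~6]{BLM2013}, with a truncation that accommodates an exceptional event.

\begin{lemma}[Concentration]\label{lem:conc}
For every $K\ge2$ there is $K'$, depending only on $K$, with the following property. Let $F$ be a real function of independent variables $\xi_1,\dots,\xi_n$. Let $F^i$ be its value when $\xi_i$ is replaced by an independent copy, and put $V=\sum_i\E\{(F-F^i)^2\mid\xi\}$. If $|F|\le n\sigma$ and $\Prob(V>\sigma^2)\le n^{-K'}$ for some $\sigma>0$, then
\[
\Prob(|F-\E F|>4t\sigma)\le2e^{-t^2}+n^{-K}\qquad\text{for all }t\ge1.
\]
\end{lemma}

\begin{proof}
Take $\sigma=1$. Let $M$ be a median of $F$, let $L=c\sqrt{\log n}$, and let $Y$ be $F-M$ clipped to $[-L,L]$. The quantity $V_Y$, defined from $Y$ as $V$ is from $F$, is at most $\min(V,4nL^2)$. For $0<\lambda\le L$, tensorisation of entropy and Jensen's inequality give
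\[
\mathrm{Ent}(e^{\lambda Y})\le\sum_i\E\big\{\lambda(Y-Y^i)_+(e^{\lambda Y}-e^{\lambda Y^i})\big\}\le\lambda^2\E(V_Ye^{\lambda Y})\le\lambda^2\big(1+4nL^2e^{2L^2}n^{-K'}\big)\E e^{\lambda Y}.
\]
For $K'$ large in terms of $c$, the bracket is at most $2$. The derivative of $\lambda^{-1}\log\E e^{\lambda Y}$ is then at most $2$, so $\E e^{\lambda(Y-\E Y)}\le e^{2\lambda^2}$. The same holds for $-Y$. Chernoff's bound gives $\Prob(|Y-\E Y|>t)\le2e^{-t^2/8}$ for $t\le4L$, and this is trivial for larger $t$.

As $Y$ has median zero, $|\E Y|\le4$. Choosing $c$ large in terms of $K$ therefore ensures $\Prob(|F-M|\ge L)=\Prob(|Y|=L)\le n^{-K}$. Hence $|\E F-M-\E Y|\le2n^{1-K}\le1$, and
\[
\Prob(|F-\E F|>3t+1)\le2e^{-9t^2/8}+n^{-K}.\qedhere
\]
\end{proof}

\paragraph{The localised equation.}
We analyse an equation for the error $d=b-\beta$ that agrees with $S_w(b)=0$ near $\beta$ and is nearly linear everywhere. It depends on $\beta$ and is used only in the proofs.

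Let $r_0=\kappa/(16R)$. Let $\chi:\C\to[0,1]$ be smooth, equal to one for $|z|\le r_0$ and to zero for $|z|\ge2r_0$, with $\|\nabla\chi\|\le2/r_0$ and $\|\nabla^2\chi\|\le C$. For $|\omega|\le R$, define
\[
f_i(z;\omega)=\chi(z)\big[\omega\{\mu(\theta_i+z)-\mu(\theta_i)\}-v_iz\big],
\]
taken to be zero for $|z|\ge2r_0$. The square bracket vanishes at $z=0$. By Lemma~\ref{lem:mu}, on $|z|\le2r_0$ its derivative has modulus at most $|\omega-1|/4+2Rr_0/3$. Multiplying by $\chi$ increases this bound at most fivefold, so
\begin{equation}\label{eq:lip}
\mathrm{Lip}\,f_i(\cdot\,;\omega)\le\tfrac54|\omega-1|+\tfrac14\kappa.
\end{equation}
Moreover $|f_i(z;\omega)|\le C\min(|z|,1)$, and the second real derivatives of $f_i$ in $z$ are bounded by $C$.

For $w,\zeta\in\C^n$ with all entries of modulus at most $R$, consider
\begin{equation}\label{eq:loc}
\Gamma_w(d):=Hd+\sum_ix_if_i(x_i^\top d;w_i)=\sum_i\zeta_ix_i.
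\end{equation}
Suppose $\|W(w)\|\le\kappa/5$. By \eqref{eq:cs} and \eqref{eq:lip}, the map $\Gamma_w-H$ is $(\kappa/2)$-Lipschitz. The contraction principle then gives a unique solution $d(w,\zeta)$, continuous in $(w,\zeta)$, and $\Gamma_w^{-1}$ is $(2/\kappa)$-Lipschitz. Set $d(w,\zeta)=0$ if $\|W(w)\|>\kappa/5$. In all cases $\|d(w,\zeta)\|\le C\sqrt n$. Define the non-linear part
\[
N(w,\zeta)=d(w,\zeta)-H^{-1}\sum_i\zeta_ix_i.
\]

Now take $\zeta_i=w_i\epsilon_i$. If $\|W(w)\|\le\kappa/5$ and $\max_i|x_i^\top d|\le r_0$, then $\beta+d\in D$, and \eqref{eq:loc} reads $S_w(\beta+d)=0$. On this event Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:ident}
\tilde\beta(w)=\beta+d(w,\zeta).
\end{equation}

\begin{lemma}[Influence of one observation]\label{lem:infl}
Suppose $\|W(w)\|\le\kappa/10$, and write $d=d(w,\zeta)$ and $N=N(w,\zeta)$. For each $i$, let $d^i$ and $N^i$ be the values obtained when $(w_i,\zeta_i)$ alone is replaced by an arbitrary pair $(w_i',\zeta_i')$ of moduli at most $R$. Put $\Delta_i=d^i-d$. Then, for all $u\in\C^p$,
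\begin{equation}\label{eq:infl}
\|\Delta_i\|\le C\sqrt h,\qquad\sum_i\langle u,\Delta_i\rangle^2\le C\|u\|^2.
\end{equation}
If also $\max_k|x_k^\top d|\le A\rho$ and $\|\sum_k(w_k-1)v_kx_kx_k^\top\|\le A\rho$, then
\begin{equation}\label{eq:inflN}
\sum_i\langle u,N^i-N\rangle^2\le C\rho^2\|u\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Changing one weight changes $\|W\|$ by at most $(R+1)h\le\kappa/10$, so $d^i$ solves its own version of \eqref{eq:loc}. Subtracting the two equations gives $\Gamma_w(d^i)-\Gamma_w(d)=g_ix_i$, where
\[
g_i=\zeta_i'-\zeta_i-e_i,\qquad e_i=f_i(x_i^\top d^i;w_i')-f_i(x_i^\top d^i;w_i).
\]
Since $|g_i|\le C$, we have $\|\Delta_i\|\le C\sqrt h$.

Let $J$ be the real-linear derivative of $\Gamma_w$ at $d$, so that $\|J^{-1}\|\le2/\kappa$. By Taylor's theorem,
\begin{equation}\label{eq:taylor}
J\Delta_i=g_ix_i-\sum_kq_{ki}x_k,\qquad|q_{ki}|\le CM_{ki},\qquad M_{ki}=|x_k^\top\Delta_i|^2.
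\end{equation}
Let $\tilde u$ be the image of $u$ under the adjoint of $J^{-1}$. Then
\[
|\langle u,\Delta_i\rangle|\le C|x_i^\top\tilde u|+C\sum_k|x_k^\top\tilde u|M_{ki}.
\]
The column sums of the non-negative matrix $M$ are $\|\Delta_i\|^2\le Ch$. If $s$ is its largest row sum, the Schur test gives $\|M\|\le C\sqrt{hs}$. Hence
\begin{equation}\label{eq:self}
\Big(\sum_i\langle u,\Delta_i\rangle^2\Big)^{1/2}\le C\big(1+\sqrt{hs}\big)\|u\|.
\end{equation}
The $k$th row sum of $M$ is $\sum_i\{\langle x_k,\Delta_i\rangle^2+\langle\mathrm ix_k,\Delta_i\rangle^2\}$. Applying \eqref{eq:self} with $u=x_k$ and $u=\mathrm ix_k$ yields $\sqrt s\le C\sqrt h+Ch\sqrt s$. As $Ch\le1/2$, we get $s\le Ch$ and $\|M\|\le Ch$. Now \eqref{eq:self} proves \eqref{eq:infl}.

Under the additional hypotheses, $|x_i^\top d^i|\le A\rho+Ch$, so $|e_i|\le C\rho$. Also $A\rho<r_0$, so the cutoff is inactive at $d$, and
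\[
J-H=\sum_k(w_k-1)v_kx_kx_k^\top+\sum_kw_k\{\mu'(\theta_k+x_k^\top d)-v_k\}x_kx_k^\top.
\]
This has norm at most $C\rho$, by Lemma~\ref{lem:mu} and \eqref{eq:cs}. From \eqref{eq:taylor},
\[
H(N^i-N)=-e_ix_i-(J-H)\Delta_i-\sum_kq_{ki}x_k.
\]
Pair this with $H^{-1}u$ and take the Euclidean norm over $i$. The first term contributes at most $C\rho\|u\|$. So does the second, by \eqref{eq:infl} applied to the image of $H^{-1}u$ under the adjoint of $J-H$. The third contributes at most $C\|M\|\|u\|\le Ch\|u\|$. This proves \eqref{eq:inflN}.
\end{proof}

\begin{lemma}[Cancellation of the bias]\label{lem:bias}
Let $\zeta_i=w_i\epsilon_i$ and $d=d(w,\zeta)$. For every fixed $K\ge4$ there is $A$ such that
\[
\|\E d\|\le\rho,\qquad\Prob\Big(\max_k|x_k^\top d|>A\rho\Big)\le n^{-K}.
\]
\end{lemma}

\begin{proof}
For $0\le l\le n$, let $d_l$ be defined like $d$, but with $\zeta_i=0$ for $i>l$. Then $d_0=0$ and $d_n=d$. We prove by induction on $l$ that
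\begin{equation}\label{eq:ind}
\|\E d_l\|\le\rho,\qquad\Prob\Big(\max_k|x_k^\top d_l|>A\rho\Big)\le n^{-K}.
\end{equation}
The quantity $A$ is fixed in Step 2 and does not depend on $l$. We may assume $A\rho\le r_0/4$. The case $l=0$ is trivial. Suppose that \eqref{eq:ind} holds for all indices below $l$.

\emph{Step 1: the mean.} Fix $1\le i\le l$. Let $\mathcal A_i$ be the event that, after $w_i$ is set equal to $1$, we have $\|W\|\le\kappa/10$ and $\max_k|x_k^\top d_{i-1}|\le r_0/2$. This event does not depend on $(w_i,y_i)$. Setting $w_i=1$ cannot increase $\|W\|$. When $\|W\|\le\kappa/10$, it moves each $x_k^\top d_{i-1}$ by at most $Ch\le r_0/4$, by \eqref{eq:infl}. Lemma~\ref{lem:gram} and the induction hypothesis therefore give $\Prob(\mathcal A_i^c)\le2n^{-K}$.

Condition on all variables other than $(w_i,y_i)$, and suppose that $\mathcal A_i$ holds. For $|\omega|,|z|\le R$, let $\Psi(\omega,z)$ be the solution of \eqref{eq:loc} with $(w_i,\zeta_i)=(\omega,z)$ and all other entries as in $d_{i-1}$. Thus
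\[
d_{i-1}=\Psi(w_i,0),\qquad d_i=\Psi(w_i,\epsilon_iw_i).
\]
By \eqref{eq:infl}, $\max_k|x_k^\top\Psi(\omega,z)|\le r_0/2+Ch<r_0$ throughout the closed bidisc. Near each of these solutions the cutoff is inactive, so \eqref{eq:loc} is holomorphic in $(d,\omega,z)$, with an invertible derivative in $d$. By the implicit function theorem and uniqueness, $\Psi$ is holomorphic in the open bidisc. It is continuous on the closed bidisc.

For any $e\in[-1,1]$, identity \eqref{eq:key} applied to $\omega\mapsto\Psi(\omega,e\omega)$ gives
\[
\E_{w_i}\Psi(w_i,ew_i)=\Psi(0,0)+\partial_\omega\Psi(0,0)+e\,\partial_z\Psi(0,0).
\]
The right-hand side is affine in $e$, and $\epsilon_i$ is centred and independent of $w_i$. Hence $\E\{(d_i-d_{i-1})\mathbf 1_{\mathcal A_i}\}=0$. Off $\mathcal A_i$ we use $\|d_i-d_{i-1}\|\le C\sqrt n$. Summing over $i\le l$,
\[
\|\E d_l\|\le Cn^{3/2-K}\le\rho.
\]

\emph{Step 2: the fluctuations.} Let $F$ be the real or imaginary part of $x_k^\top d_l$, viewed as a function of the independent pairs $(w_i,y_i)$. We have $|F|\le C\sqrt{nh}$. By \eqref{eq:infl}, $V\le Ch$ whenever $\|W\|\le\kappa/10$. By Lemma~\ref{lem:gram}, this fails with probability at most $n^{-K'}$, for any prescribed $K'$. These bounds use neither $l$ nor the induction hypothesis.

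Apply Lemma~\ref{lem:conc} with exponent $K+2$, $\sigma=C\sqrt h$ and $t^2=(K+2)\log n$. It gives $|F-\E F|\le C\rho$ outside an event of probability $3n^{-K-2}$. Step 1 gives $|\E F|\le\rho$. A union bound over the $2n$ choices of $F$ proves \eqref{eq:ind}, with an $A$ that depends only on $K$ and $B$.
\end{proof}

\begin{lemma}[Matching mixtures]\label{lem:match}
Let $m\ge2$. Let $Q_{\alpha,s}$ be the law of $m$ independent binary variables, the first with log-odds $\alpha+s$ and the others with log-odds $2\alpha$. There are probability measures $\pi_s$ on $[0,1/4]$, indexed by $|s|\le e^{-12m}$, such that $\int Q_{\alpha,s}\,d\pi_s(\alpha)$ does not depend on $s$, and $\pi_0(\alpha\ne0)=e^{-m}/m$.
\end{lemma}

\begin{proof}
Let $M=2m-1$ and $t(y)=y_1+2\sum_{l\ge2}y_l\in\{0,\dots,M\}$. Then
\[
Q_{\alpha,s}(y)=\frac{e^{\alpha t(y)+sy_1}}{Z(\alpha,s)},\qquad y_1=t(y)\bmod2,
\]
where $Z$ is the normalising constant. For $\alpha\in[0,1/4]$ we have $1\le Z(\alpha,0)\le e^m$.

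Take the grid $a_l=l/(4M)$, $0\le l\le M$. Let $\pi_0$ put mass $e^{-m}/(mM)$ on each non-zero grid point and the remaining mass at zero. Set
\[
\nu_l=\frac{\pi_0(a_l)}{Z(a_l,0)}\ge\frac{e^{-3m}}2,\qquad L(t)=\sum_l\nu_le^{a_lt}\le e^{M/4}\quad(0\le t\le M).
\]
The mixture at $s=0$ gives $y$ the probability $L\{t(y)\}$.

Let $u_t=e^{t/(4M)}$, and let $\sum_{l=0}^M\lambda_lu^l$ be the polynomial taking the values
\[
\big(e^{-s(t\bmod2)}-1\big)L(t)\quad\text{at }u=u_t,\qquad t=0,\dots,M.
\]
These values have modulus at most $2|s|e^{M/4}$. We have $1+u_t\le3$ and $|u_t-u_{t'}|\ge|t-t'|/(4M)$. The coefficients of the $t$th Lagrange basis polynomial therefore have absolute sum at most $(12M)^M/\{t!(M-t)!\}$. Summing over $t$ and using $M!\ge(M/e)^M$,
\[
\sum_l|\lambda_l|\le2|s|e^{M/4}(24e)^M\le2|s|\,84^M\le\frac{e^{-3m}}2.
\]
Hence $\pi_s(a_l)=(\nu_l+\lambda_l)Z(a_l,s)$ is non-negative. Since $u_t^l=e^{a_lt}$,
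\[
\sum_l\pi_s(a_l)Q_{a_l,s}(y)=e^{sy_1}\sum_l(\nu_l+\lambda_l)e^{a_lt(y)}=L\{t(y)\}.
\]
Summing over $y$ shows that $\pi_s$ has total mass one.
\end{proof}

\subsection*{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
The non-constant terms in the braces of \eqref{eq:law} integrate to zero. Their total modulus is at most $2/R+R/\{4(R-1)\}<1$, so \eqref{eq:law} is a density. Its Fourier coefficients are $\E e^{\mathrm i\phi}=1/R$ and $\E e^{\mathrm ik\phi}=-(1-a)/(aR^k)$ for $k\ge2$. Thus $\E w=(1-a)+a=1$, and $\E w^k=(1-a)-(1-a)=0$ for $k\ge2$. This is \eqref{eq:key} for polynomials. The general case follows by uniform approximation on the disc, under which both sides converge. Finally, $\E|w-1|\le a(R+1)\le10/R=\kappa/20$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
For $b,b'\in D$ and $d=b-b'$, we have $S_w(b)-S_w(b')=\sum_iw_im_ix_ix_i^\top d$, where $m_i$ is the average of $\mu'$ along the segment from $x_i^\top b'$ to $x_i^\top b$. By Lemma~\ref{lem:mu}, $\re m_i\ge\kappa/2$ and $|m_i|\le1/3$. Hence
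\[
\langle d,S_w(b)-S_w(b')\rangle\ge\Big(\frac\kappa2-\frac{\|W\|}3\Big)\|d\|^2\ge\frac\kappa3\|d\|^2,
\]
and \eqref{eq:cs} gives $\|S_w(b)-S_w(b')\|\le\|d\|$. The map $b\mapsto b-(\kappa/3)S_w(b)$ is therefore Lipschitz on $D$ with constant $(1-\kappa^2/9)^{1/2}$. The projection $\Pi_D$ is non-expansive, so the composition has a unique fixed point. By the characterisation of projections onto convex sets, the fixed points are exactly the solutions of the stated inequality. A root of $S_w$ in $D$ is such a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Let $d^{(t)}$ and $N^{(t)}$ be the values of $d$ and $N$ at $w=w^{(t)}$ and $\zeta_i=w_i^{(t)}\epsilon_i$. Let $K'$ be given by Lemma~\ref{lem:conc} for $K=6$. Let $\mathcal G$ be the event that all hypotheses of Lemma~\ref{lem:infl} hold for each of the $T$ draws. Since $T\le n$, Lemmas~\ref{lem:gram} and~\ref{lem:bias}, applied with a large enough exponent, give $\Prob(\mathcal G^c)\le n^{-\max(K',6)}$.

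On $\mathcal G$, identity \eqref{eq:ident} holds for every draw. This proves \eqref{eq:sup}, and it gives, for $u\in\R^p$,
\[
u^\top(\hat\beta-\beta)-u^\top H^{-1}X^\top\epsilon=F_1+F_2,
\]
where
\[
F_1=\frac1T\sum_t\langle u,N^{(t)}\rangle,\qquad F_2=\frac1T\sum_{t,i}\re(w_i^{(t)}-1)\,\epsilon_i\,u^\top H^{-1}x_i.
\]

Regard $F_1$ as a function of the independent variables $\xi_i=(y_i,w_i^{(1)},\dots,w_i^{(T)})$. On $\mathcal G$, \eqref{eq:inflN} and convexity give $V\le C\rho^2\|u\|^2$. Everywhere, $|F_1|\le C\sqrt n\|u\|\le Cn\rho\|u\|$. Since $\E(w_i\epsilon_i)=0$, we have $\E N^{(t)}=\E d^{(t)}$, so $|\E F_1|\le\rho\|u\|$ by Lemma~\ref{lem:bias}. Lemma~\ref{lem:conc} now gives, for any real $t\ge1$,
\[
\Prob(|F_1|>C\rho t\|u\|)\le2e^{-t^2}+n^{-6}.
\]

Given $y$, the variable $F_2$ is a sum of independent centred terms. The squares of their bounds sum to at most $C\|u\|^2/T\le C\rho^2\|u\|^2$. Hoeffding's inequality gives $\Prob(|F_2|>C\rho t\|u\|)\le2e^{-t^2}$. Since $\|u\|\le\se(u)$ and $2n^{-6}\le n^{-5}$, these bounds prove \eqref{eq:exp}.
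\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Write $u^\top H^{-1}X^\top\epsilon/\se(u)=\sum_ic_i\epsilon_i$. This sum has variance one, and
\begin{equation}\label{eq:ci}
|c_i|\le(x_i^\top H^{-1}x_i)^{1/2}\le(h/\kappa)^{1/2}.
\end{equation}
By the Berry--Esseen theorem, its distribution function is within $\Lambda\rho$ of $\Phi$. On the real line $|(\log\mu')'|\le1$. Hence \eqref{eq:sup} shows that, with probability at least $1-n^{-5}$,
\begin{equation}\label{eq:se}
e^{-\Lambda\rho/2}\le\widehat\se(u)/\se(u)\le e^{\Lambda\rho/2}\quad\text{for all }u\ne0.
\end{equation}
Apply \eqref{eq:exp} with $t^2=\log(1/\rho)$. The Kolmogorov distance is then at most a universal multiple of $\Lambda\rho\sqrt{\log(1/\rho)}$. Since $\Lambda\le\rho^{-1/4}$ and $\rho\le e^{-4C_0}$, this is at most $\rho^{1/2}$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fdr}]
Assumption~\ref{as:h} gives $7\Lambda\rho\le\eta\le1/2$. Fix $j\in\mathcal H_0$ and $1\le t\le5\sqrt{\log n}$. Use \eqref{eq:se}, and \eqref{eq:exp} with $2t$ in place of $t$. Outside an event of probability $4e^{-4t^2}+2n^{-5}$, the inequality $|Z_j|\ge t$ implies $|\sum_ic_i\epsilon_i|\ge t(1-3\Lambda\rho)$.

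By \eqref{eq:ci}, $t\max_i|c_i|/3\le\Lambda\rho$. Bernstein's inequality therefore bounds the probability of the last event by
\[
2\exp\bigg\{-\frac{t^2(1-3\Lambda\rho)^2}{2(1+\Lambda\rho)}\bigg\}\le2e^{-(1-\eta)t^2/2}.
\]
As $4e^{-4t^2}\le e^{-t^2/2}$, we obtain $\Prob(|Z_j|\ge t)\le3e^{-(1-\eta)t^2/2}+2n^{-5}$. At $t=5\sqrt{\log n}$ this bound is below $n^{-4}$, and for $t<1$ it exceeds one. Hence
\[
\Prob(|Z_j|\ge t)\le3e^{-(1-\eta)t^2/2}+n^{-4}\qquad\text{for all }t\ge0.
\]
The right-hand side is continuous and strictly decreasing in $t$, so $\Prob(P_j\le\alpha)\le\alpha$.

The rest is the reshaping argument of \citet{BR2008}. The function $\varphi(l)=1/\{l\log^2(ep/l)\}$ is first decreasing and then increasing on $[1,p]$, with either part possibly empty. Thus
\[
\sum_{l=1}^p\varphi(l)\le\int_1^p\varphi+\varphi(1)+\varphi(p)\le3.
\]
Let $\gamma_r=\{q/(3p)\}\sum_{l\le r}l\varphi(l)$, with $\gamma_0=0$. Keeping only the terms with $l\ge r/2$ shows that $\gamma_r\ge\alpha_r$. The $\alpha_r$ are increasing, so $|\Sel|=\hat k$, and
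\[
\frac{\mathbf 1\{j\in\Sel\}}{|\Sel|\vee1}\le\sum_{r=1}^p\frac1r\,\mathbf 1\{\gamma_{r-1}<P_j\le\gamma_r\}.
\]
The right-hand side is a non-increasing function of $P_j>0$. For $j\in\mathcal H_0$, its expectation is therefore at most $\sum_r(\gamma_r-\gamma_{r-1})/r\le q/p$. Summing over $\mathcal H_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:power}]
Since $\rho\to0$, we have $n\to\infty$, $\eta\to0$ and $\Lambda\rho\to0$. By Theorem~\ref{th:exp} and \eqref{eq:se}, $(\hat\beta_j-\beta_j)/\se_j=O_p(1)$ and $\widehat\se_j/\se_j\to1$ in probability, uniformly in $j$. Hence the set
\[
\mathcal K'=\{j\in\mathcal K:Z_j^2\ge2(1+c)\log(p/k)\}
\]
satisfies $\E|\mathcal K'|/k\to1$. Let $r=\lceil k/2\rceil$. For all large $n$ and every $j\in\mathcal K'$,
\[
P_j\le3(k/p)^{(1+c)(1-\eta)}+n^{-4}\le\frac{qk}{12p\log^2(4ep/k)}\le\alpha_r,
\]
where we used $p/k\to\infty$ and $p\le n$. With probability tending to one, $|\mathcal K'|\ge r$. On that event $\hat k\ge r$, and so $\mathcal K'\subseteq\Sel$.
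\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Index the observations by $(g,l)$, with $1\le g\le G$ and $1\le l\le m$. Let $U$ consist of $G/m$ columns of a Hadamard matrix of order $G$. Write $\beta=(\alpha,b)\in\R^G\times\R^{G/m}$, with $\mathcal J$ indexing $b$. Define the design by the log-odds
\[
\theta_{g,1}=\alpha_g+(Ub)_g,\qquad\theta_{g,l}=2\alpha_g\quad(l\ge2).
\]

Suppose $\|X\beta\|^2=4(m-1)\|\alpha\|^2+\|\alpha+Ub\|^2\le1$. Then $\|\alpha\|^2\le1/(2m)\le1/4$, so $\|Ub\|\le3/2$ and $\|b\|\le3/(2\sqrt G)$. In particular $X$ has full column rank. Each row of $U$ has norm $\sqrt{G/m}$, so $|(Ub)_g|\le3/(2\sqrt m)$. Every $\theta_{g,l}^2$ is therefore at most $5/m$. The leverage of an observation is the supremum of its squared log-odds over $\|X\beta\|\le1$, so $h\le5/m\le5p/n$.

In the same way, $\{(X^\top X)^{-1}\}_{jj}\le9/(4G)$ for $j\in\mathcal J$. On $\mathcal B$ we have $v_i\ge\mu'(1)>1/6$, and $p\le3G/2$. This proves (a).

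Let $\Pi_\emptyset$ be the prior under which $b=0$ and the $\alpha_g$ are independent with law $\pi_0$ from Lemma~\ref{lem:match}. For $\mathcal K\subseteq\mathcal J$ of size $k$, let $\Pi_{\mathcal K}$ be the prior under which $b=(\delta/k)\mathbf 1_{\mathcal K}$ and the $\alpha_g$ are independent with laws $\pi_{(Ub)_g}$. These laws are defined because $|(Ub)_g|\le\delta$. All these priors are supported in $\mathcal B$. By Lemma~\ref{lem:match} and independence across groups, they all give $y$ the same marginal distribution.

For (b), compare $\Pi_\emptyset$ with $\Pi_{\{j\}}$. The events $\{|\check\beta_j|\ge\delta/2\}$ and $\{|\check\beta_j-\delta|\ge\delta/2\}$ cover the sample space. One of them has probability at least $1/2$ under the common marginal distribution. The claim follows by bounding the corresponding prior average by the supremum.

For (c), work under $\Pi_\emptyset$. Let $N_1$ be the number of non-zero coefficients, so that $\E N_1=Ge^{-m}/m=e^{-m}|\mathcal J|$. Let $N_0=|\Sel\cap\mathcal J|$. Every variable in $\mathcal J$ is null, so the false discovery proportion satisfies $\mathrm{FDP}\ge N_0/(N_0+N_1)$, with $0/0=0$. Therefore
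\[
\frac{N_0}{|\mathcal J|}\le\mathrm{FDP}\cdot\frac{N_0+N_1}{|\mathcal J|}\le\mathrm{FDP}+\frac{N_1}{|\mathcal J|},
\]
and $\E N_0/|\mathcal J|\le q+e^{-m}$. The law of $\Sel$ is the same under every $\Pi_{\mathcal K}$ as under $\Pi_\emptyset$. The average of $\E|\Sel\cap\mathcal K|/k$ over all $\mathcal K$ of size $k$, and over $\beta\sim\Pi_{\mathcal K}$, thus equals $\E N_0/|\mathcal J|$. Some pair $(\mathcal K,\beta)$ does not exceed this average.
\end{proof}

\end{document}
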